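# Magnetic order in the triangular-lattice bilayer Heisenberg model with ferromagnetic planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spin-half Heisenberg model on two triangular planes, with antiferromagnetic interplane coupling $J_\perp$ and ferromagnetic intraplane coupling $J=\lambda J_\perp$. Series expansions about the dimer limit point to a transition near $\lambda=-0.26$, but give no control of the phase beyond it. We prove that for all sufficiently negative $\lambda$ the ground state is ordered, with spontaneous staggered magnetization at least $\frac12-|\lambda|^{-1/8}$. In this regime the ordering susceptibility of an $L\times L$ system grows at least linearly in $L$, and the triplet gap is at most of order $L^{-1/2}$. The model therefore has a quantum phase transition at a finite negative $\lambda$. The proof does not use reflection positivity.

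PACS: 75.10.Jm, 75.40.Cx, 75.50.Ee

Bilayer Heisenberg magnets are standard examples of a quantum phase transition between local singlets and magnetic order. The singlet side is under mathematical control, because a weak coupling between dimers cannot close the gap [1]. The ordered side is much harder. It breaks a continuous symmetry, and its gapless spin waves prevent the use of the usual convergent expansions.

Proofs of ground-state order in Heisenberg antiferromagnets have relied on reflection positivity [2]. This includes the recent computer-assisted proof for the spin-half square lattice [3]. Mishra and Senthilkumar [4] have extended such results to the Hubbard model and to nearly uniform couplings, still using a reflection positive reference system. Reflection positivity fails for the quantum ferromagnet [5], so these methods are not available when the planes are ferromagnetic.

A different approach appears in recent preprints of OpenAI [6], which prove spontaneous magnetization of the pure ferromagnet at low positive temperature in $d\ge3$. There, selected loops of the path representation are pinned, and the loss of magnetization is bounded by the return probability of a random walk among obstacles. That theorem does not cover antiferromagnetic bonds or two-dimensional ground states.

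Our subject is the triangular bilayer of Singh and Elstner [7]. From tenth-order dimer series they located a transition at $\lambda_c=-0.2636\pm0.0001$ for ferromagnetic planes, and another near $\lambda=1.2$ for antiferromagnetic planes. For the antiferromagnetic square bilayer, the corresponding transition is known accurately from quantum Monte Carlo [8]. In Ref. [7] the ordered phase is inferred by extrapolation from the disordered side. We know of no proof that it exists at any coupling.

We give such a proof for ferromagnetic planes. The question is not perturbative even at large $|\lambda|$. The decoupled planes are gapless, and any $J_\perp>0$ makes the finite-volume ground state a singlet and changes the spin-wave dispersion from quadratic to linear.

Three ingredients come from Ref. [6]: the induction over sparse sets of pins, the inequality (7), and the determinant identity behind (9). We rederive them for loops that reverse their direction in imaginary time at the interplane bonds. The estimate of the return probability, Eqs. (11)–(19), is new. It uses imaginary time as the third dimension, together with the sixfold connectivity of the triangular lattice.

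The Hamiltonian is

$$
H=J_\perp\sum_i \mathbf S_{A,i}\cdot\mathbf S_{B,i}+J\sum_{\langle i,j\rangle}\left[\mathbf S_{A,i}\cdot\mathbf S_{A,j}+\mathbf S_{B,i}\cdot\mathbf S_{B,j}\right],\tag{1}
$$

with $J_\perp>0$ and $\lambda=J/J_\perp<0$. We identify the triangular lattice with $\mathbb Z^2$, with bonds along $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$. Distances are in the maximum norm unless stated otherwise. The order parameter is $O=\sum_i(S^z_{A,i}-S^z_{B,i})$. Let $E_L(h)$ be the ground-state energy of $H-hO$ on the $L\times L$ torus. The spontaneous staggered magnetization and the ordering susceptibility are

$$
m_s=\lim_{h\downarrow0}\lim_{L\to\infty}\frac{E_L(0)-E_L(h)}{2hL^2},\qquad \chi_L=-\frac{E_L''(0)}{L^2}.\tag{2}
$$

Let $\Delta_L$ be the excitation energy of the lowest triplet at $\mathbf q=0$.

*Theorem.* There is a finite $\lambda_0$ such that the following hold for every $\lambda\le-\lambda_0$.

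(a) Let $\Lambda$ be any finite set of sites. Fix the spins outside $\Lambda$ to be up in plane $A$ and down in plane $B$. Then at zero temperature, for every $y\in\Lambda$,

$$
\langle S^z_{A,y}\rangle=-\langle S^z_{B,y}\rangle\ge\tfrac12-|\lambda|^{-1/8}.\tag{3}
$$

(b) $m_s\ge\frac12-|\lambda|^{-1/8}>0$.

(c) $\chi_L\ge cL$ and $\Delta_L\le c^{-1}L^{-1/2}$ for all $L\ge3$, where $c>0$ depends only on the couplings.

Most of the work is in part (a), for which we use a discrete form of the loop representation [9]. Choose units with $J=-2$, put $\varepsilon=1/|\lambda|$, and rotate plane $B$ by $\pi$ about the second spin axis. All fixed spins are now up. Up to a constant,

$$
H=\sum_{\text{intraplane}}(1-X)+\varepsilon\sum_{\text{rungs}}(1-X).\tag{4}
$$

On an intraplane bond $X$ exchanges the two spins. On a rung, $X=\sum_{s,s'}|ss\rangle\langle s's'|$. The parameters used below are listed in Table I. The letter $C$ denotes absolute constants, which may depend on $b$ and $\delta$. Throughout, $N$ is larger than an absolute constant.

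| Parameter | Choice | Role |
|---|---|---|
| $b$ | $2^{100}$ | ratio of successive block sizes |
| $\delta$ | $56e\delta=(2eb^4)^{-4}$ | duration of a slab |
| $N$ | integer part of $\varepsilon^{-2/7}$ | initial scale |
| $p$ | $N^{-4/9}$ | bound on the obstacle density |
| $R_*$ | least $2^sN$, $s\in\mathbb N$, exceeding $N\,\#\Lambda$ | largest scale |
| $\beta$ | any multiple of $\delta$ with $\beta\ge(R_*+2)\delta$ | inverse temperature |
| $M$ | any integer $\ge N^3$ | steps per slab |

TABLE I. Parameters of the proof.

Divide the periodic imaginary time into *steps* of length $q=\delta/M$. The instants between steps are *cuts*, labelled by integers $t$. *Slab* $k$ runs from cut $kM$ to cut $(k+1)M$. In each step we apply, in a fixed order, one *gate* $(1-q_g)+q_gX$ for every bond that touches $\Lambda$. Here $q_g=q$ on intraplane bonds and $q_g=\varepsilon q$ on rungs. On expanding the product, the gates become independently *active* with probabilities $q_g$.

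The gates cut the world lines of the spins into finitely many *segments*. Orient these forward in time in plane $A$ and backward in plane $B$. Every gate, including a rung gate, then has two inputs and two outputs. An inactive gate continues each input along its own world line, and an active gate exchanges the two outputs. On a rung this joins the two earlier segments to each other and the two later segments to each other, as $X$ requires. A gate configuration $\omega$ thus defines a permutation $\pi$ of the segments. Its cycles are the loops, and the spin is constant on each loop.

A *pin* is a segment whose spin is required to be up. Let $D_0$ consist of all segments at sites outside $\Lambda$. For $D\supseteq D_0$, let $\nu_D$ be the number of loops that avoid $D$, and let $\mathcal U_D$ be their union. Let $\mathbb P_D$ be the independent law of $\omega$ reweighted by $2^{\nu_D}$ and normalized, with expectation $\mathbb E_D$. If $u$ is the segment of site $y$ of plane $A$ at cut $0$, the Trotter formula gives

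$$
\langle S^z_{A,y}\rangle_\beta=\lim_{M\to\infty}\tfrac12\left[1-\mathbb P_{D_0}(u\in\mathcal U_{D_0})\right].\tag{5}
$$

For $j\ge0$, partition $\mathbb Z^2$ into nested *level-$j$ squares* of side $b^j$. Call a set of sites *sparse* if, for every $j$, each level-$j$ square contains at most $6\cdot2^j$ of them. Every set of at most six sites is sparse, and so is every subset of a sparse set. A sparse set has at most $CR^{1/100}$ sites within distance $R\ge1$ of any point. We identify a set of segments of plane $A$ at one cut with its set of sites.

*Proposition.* For $N$ large enough, every $D\supseteq D_0$, and every sparse set $T$ of segments of plane $A$ at one cut,

$$
\mathbb P_D(T\subseteq\mathcal U_D)\le p^{|T|}.\tag{6}
$$

We prove this by downward induction on $|D|$. If $T$ meets $D$, the probability is zero. This also settles the case in which every segment is pinned. Otherwise put $n=|T|\ge1$ and $D'=D\cup T$, and place $T$ at cut $0$. We may assume (6) for $D'$, at every cut.

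We first reduce (6) to a return probability. For $u\in D'$, let $\sigma(u)$ be the next pin of $D'$ along the loop through $u$. Let $Y$ be the number of $u\in T$ with $\sigma(u)\in T$, and put $r=\mathbb E_{D'}Y/n$. We claim that

$$
\mathbb P_D(T\subseteq\mathcal U_D)\le(2r)^n.\tag{7}
$$

A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Identifying variables, differentiating, and setting variables to real values all preserve stability, unless the result vanishes identically [10].

The average of $\prod_u(\xi_u+\zeta_{\pi(u)})$ over independent gates is a product with one factor for each gate:

$$
(1-q_g)(\xi_1+\zeta_1)(\xi_2+\zeta_2)+q_g(\xi_1+\zeta_2)(\xi_2+\zeta_1).
$$

This factor equals $(\xi_1+\zeta_2)(\xi_2+\zeta_2)[(1-q_g)\phi(\xi_1)+q_g\phi(\xi_2)]$, where $\phi(\xi)=(\xi+\zeta_1)/(\xi+\zeta_2)$. The zero and the pole of $\phi$ lie in the lower half-plane. Hence $\phi$ maps the upper half-plane onto a disc, or a point, that omits $0$. By convexity each factor is stable, and so is the product.

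For each segment $v\notin D'$ in turn, set $\xi_v=\zeta_v=s$ and take the coefficient of $s$. This replaces $(\xi_u+s)(s+\zeta_{u'})$ by $\xi_u+\zeta_{u'}$, and replaces the factor $2s$ of a fixed point by $2$. The result is a positive multiple of $\mathbb E_{D'}\prod_{u\in D'}(\xi_u+\zeta_{\sigma(u)})$, which is therefore stable.

Now differentiate in $\xi_u$ for all $u\in D'\setminus T$, and set the other $\xi_u$ to zero. Set $\zeta_v=s$ on $T$ and $\zeta_v=1$ elsewhere. We find that $\mathbb E_{D'}s^Y$ has only real roots. So $Y$ is distributed as a sum of $n$ independent Bernoulli variables, and the arithmetic–geometric mean inequality gives $\mathbb P_{D'}(Y=n)\le r^n$. The event $Y=n$ is the event $T\subseteq\mathcal U_D$. Finally, $\nu_{D'}\le\nu_D\le\nu_{D'}+n$ implies $\mathbb P_D\le2^n\mathbb P_{D'}$. This proves (7).

It remains to show that $r\le p/2$. From now on $\omega$ has the law $\mathbb P_{D'}$. Switching one gate splits one loop or merges two, and so changes $\nu_{D'}$ by at most one. Hence, for distinct gates,

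$$
\mathbb P_{D'}(g_1,\dots,g_l\text{ are active})\le\prod_{a=1}^l2q_{g_a}.\tag{8}
$$

We next express $r$ through a random walk. Call the segments of $\mathcal U_{D'}$ *obstacles*, and all other segments *clear*. A gate is *frozen* if one of its inputs is an obstacle, and *free* otherwise. The *environment* consists of the obstacles and the states of the frozen gates.

A configuration has a given environment exactly when it agrees with it on the frozen gates and every loop of clear segments meets $D'$. Call the latter event $G$. The weight $2^{\nu_{D'}}$ is the same for all these configurations. Given the environment, the free gates therefore have their independent law conditioned on $G$.

Let $\Pi_{uv}=\mathbf 1\{\pi(u)=v\}$ on the clear segments. Let $K$ be the mean of $\Pi$ over independent free gates, without conditioning on $G$. This doubly stochastic matrix defines a Markov chain, which we call *the walk*. Let $V$ be the set of clear segments outside $D'$. For $u,v\in D'$,

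$$
\det(1-\Pi_{VV})=\mathbf 1_G,\qquad
\det\begin{pmatrix}\Pi_{uv}&-\Pi_{uV}\\ \Pi_{Vv}&1-\Pi_{VV}\end{pmatrix}=\mathbf 1_G\,\mathbf 1\{\sigma(u)=v\}.
$$

Indeed, if $G$ fails, the indicator of a loop contained in $V$ gives a null vector of both matrices. If $G$ holds, $\Pi_{VV}$ is nilpotent, and the Schur complement follows the loop from $u$ to its next pin.

Switching a gate changes either matrix by a matrix of rank at most one. Both determinants are therefore affine in each gate variable, and their averages are obtained by replacing $\Pi$ with $K$. In particular $\det(1-K_{VV})>0$, so the substochastic matrix $K_{VV}$ has spectral radius less than one. Dividing the two averages gives

$$
\mathbb P_{D'}(\sigma(u)=v\mid\text{environment})=K_{uv}+K_{uV}(1-K_{VV})^{-1}K_{Vv}.
$$

The right side is the probability that the next pin visited by the walk from $u$ is $v$. Let $f(u)$ be the probability that the walk from $u$ visits $T$ before $D_0$, counting its starting point. Ignoring the other pins can only increase the chance of a return, so

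$$
r\le\frac1n\,\mathbb E_{D'}\sum_{i\in T}(Kf)(i).\tag{9}
$$

We have $f=1$ on $T$, $f=0$ on $D_0$, and $f=Kf$ elsewhere. For a free gate, let $\nabla_gf$ be the difference of $f$ between its two outputs. For a frozen gate, set $\nabla_gf=0$. Summing the one-step variance of $f$ over all clear segments, and using that $K$ is doubly stochastic, we obtain

$$
\sum_gq_g(\nabla_gf)^2\le\sum_u\left[K(f^2)-(Kf)^2\right](u)=\sum_u\left[f^2-(Kf)^2\right](u)\le n.\tag{10}
$$

The rest of the argument takes place in plane $A$, at times strictly between cut $0$ and its periodic image. Write $f(y,t)$ for the value of $f$ at site $y$ and cut $t$. Sites outside $\Lambda$ are always clear, with $f=0$. For $i\in T$, let $\mathcal E_i(R)$ be the part of the first sum in (10) that comes from gates touching plane $A$ within distance $R$ of $i$. Since $T$ is sparse,

$$
\sum_{i\in T}\mathcal E_i(R)\le CR^{1/100}n.\tag{11}
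$$

Let $I$ be a run of consecutive steps, of duration $\tau\le\delta$. Call a site *open* in $I$ if it is clear at the first cut and no active gate touches it during $I$. It is then clear throughout $I$. Let $\mathcal E(z,I)$ be the sum of $q_g(\nabla_gf)^2$ over the gates of $I$ that touch $z$. If $y$ and $y'$ are joined by a self-avoiding path $\gamma$ of open sites, then for any cuts $t,t'$ of $I$,

$$
|f(y,t)-f(y',t')|^2\le\frac{C|\gamma|}{\tau}\sum_{z\in\gamma}\mathcal E(z,I).\tag{12}
$$

To see this, note that along an open site $z$, the equation $f=Kf$ lets $f$ change by at most $q_g|\nabla_gf|$ at each gate. These $q_g$ sum to at most $7\tau$, so the total change is at most $[7\tau\,\mathcal E(z,I)]^{1/2}$. The gates on a bond between two open sites $z,z'$ are free, and their $q_g$ sum to $\tau$. One of them therefore has $(\nabla_gf)^2\le\mathcal E(z,I)/\tau$. A bond outside $\Lambda$ has no gates, but there $f=0$ at both ends. Adding these bounds along $\gamma$ gives (12).

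We now use the induction hypothesis to show that the open sites of each slab are well connected. Suppose that none of the $l$ sites of a given sparse set is open in a given slab. Then either at least $l/2$ of them are obstacles at the first cut, or at least $l/4$ of the gates touching them are active. The sum of $2q_g$ over the gates touching them is at most $14\delta l$. By (6) and (8), the probability is at most

$$
2^lp^{l/2}+(56e\delta)^{l/4}\le(eb^4)^{-l}.\tag{13}
$$

In a given slab, call a level-$0$ square *bad* if its site is not open. Call a level-$(j+1)$ square bad if at least two of its $b^2$ subsquares of level $j$ are bad. All other squares are *good*. Choosing two bad subsquares repeatedly, as in the binary-tree argument of Ráth [11], we find in any bad level-$j$ square a sparse set of $2^j$ sites that are not open. There are at most $(b^4)^{2^j}$ possible choices. By (13),

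$$
\mathbb P_{D'}(\text{a given level-}j\text{ square is bad})\le e^{-2^j}.\tag{14}
$$

The *core* of a good level-$0$ square is its site. The core of a larger good square is the union of the cores of its good subsquares. Cores have three properties:

1. A core is a connected set of open sites.
2. The cores of two good squares of equal level that share a side are joined by a bond.
3. If a square is good in two consecutive slabs, its two cores intersect.

These follow together by induction on the level. For the first, a $b\times b$ grid remains connected when one cell is removed. For the second, at most two of the $b$ facing pairs of subsquares contain a bad one. For the third, some subsquare is good in both slabs.

The cores allow us to replace $f$ by a function on a box of $\mathbb Z^3$ with no obstacles. Fix $i\in T$ and define

$$
Q_R=\{(y,k):|y-i|\le R,\ 1\le k\le R\},\qquad j(R)=\left\lfloor\tfrac1{100}\log_bR\right\rfloor.
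$$

To the point $(y,k)$ assign the level $j(R)$ with $R=\max(N,|y-i|,k)$. Let $\mathcal G_i$ be the event that, for every $(y,k)\in Q_{R_*}$, the squares containing $y$ at its assigned level and at the next level are both good in slab $k$. By (14), $\mathcal G_i$ fails with probability at most

$$
\sum_{R\ge N}CR^3\exp\left(-\tfrac12R^{1/10000}\right)\le1/N.
$$

On $\mathcal G_i$, choose a site $z(y,k)$ in the core of the square that contains $y$ at its assigned level. Put $F(y,k)=f(z(y,k),kM)$.

Consider two points of $Q_R$ that are nearest neighbors in $\mathbb Z^3$, with $N\le R\le R_*$. Their levels differ by at most one. At the larger level, both chosen sites lie in the cores of good squares of side at most $bR^{1/100}$. If the points are in the same slab, these squares coincide or share a side. If they are in consecutive slabs, the squares coincide and the cores intersect.

In either case the chosen sites are linked by at most two open paths, each with at most $CR^{1/50}$ sites. We apply (12) to these paths with $\tau=\delta$. Each gate is used by at most $CR^{1/50}$ pairs of points, so

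$$
\sum_{Q_R}|\nabla F|^2\le CR^{1/25}\,\mathcal E_i(2R).\tag{15}
$$

Let $a_R$ be the mean of $F$ on $Q_R$. The Poincaré inequality for a three-dimensional box gives

$$
|a_R-a_{2R}|^2\le CR^{-1}\sum_{Q_{2R}}|\nabla F|^2.
$$

Also, $F$ vanishes farther than $R_*^{1/100}$ from $\Lambda$, so $a_{R_*}\le C/N$. Summing over dyadic scales, we get $a_N\le C/N+CW_i$, where

$$
W_i=\sum_{R=N,2N,4N,\dots}R^{-12/25}\,\mathcal E_i(4R)^{1/2}.
$$

Within one slab, apply the two-dimensional Poincaré inequality to $O(\log N)$ nested squares shrinking to a site. It shows that $F$ differs from its mean on that slice of $Q_N$ by at most $C\log N\,(\sum|\nabla F|^2)^{1/2}$, where the sum runs over the slice. Averaging over the slices and using (15),

$$
\frac1N\sum_{k=1}^N\max_{|y-i|\le N}F(y,k)\le\frac CN+CW_i\log N.\tag{16}
$$

By (11) and the Cauchy–Schwarz inequality, in every environment,

$$
\frac1n\sum_{i\in T}W_i\le CN^{-12/25+1/200}=CN^{-0.475}.\tag{17}
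$$

The walk need not stay on a core, so we must also bound $f$ on the other clear sites. Put $w=b^{j(N)}\le N^{1/100}$. Call a cut $t$ *regular* for $i$ if both of the following hold:

- In the next step, no active gate touches plane $A$ within distance $2N$ of $i$.
- At cut $t$, every site within distance $N$ of $i$ has at most five obstacles within distance $8w$ of it.

Any six sites form a sparse set. By (8) and (6), a cut is irregular with probability at most

$$
CN^2q+CN^2w^{12}p^6\le CN^{-1/2}.
$$

Suppose that $\mathcal G_i$ holds. Let $t$ be a regular cut in slab $k$, where $1\le k\le N$, and let $y$ be clear at $t$ with $|y-i|\le N$. The site $z=z(y,k)$ is also clear at $t$, and its graph distance from $y$ is at most $2w$.

One of the six hexagons at graph distances $2w+1,\dots,2w+6$ from $y$ contains no obstacle. Of the six disjoint lattice rays from $y$, one reaches this hexagon without meeting an obstacle. The same is true of $z$. Thus $y$ and $z$ are joined by a path of at most $Cw$ clear sites, all of which are open during the next step.

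Apply (12) to this path with $\tau=q$, and then to the single site $z$ with $\tau=\delta$. This gives

$$
f(y,t)\le F(y,k)+C\left(w\,\mathcal E_i^{(t)}/q\right)^{1/2}+C\left(\mathcal E_i^{[k]}\right)^{1/2},
$$

where $\mathcal E_i^{(t)}$ and $\mathcal E_i^{[k]}$ are the parts of $\mathcal E_i(2N)$ from that step and from slab $k$. Average over the $NM$ cuts with $M\le t<(N+1)M$. Since $Mq=\delta$, the last two terms contribute at most $C[w\,\mathcal E_i(2N)/N]^{1/2}\le CW_i$. With (16) we obtain, on $\mathcal G_i$,

$$
\frac1{NM}\sum_{t\text{ regular}}\ \max_{\substack{y\text{ clear at }t\\|y-i|\le N}}f(y,t)\le\frac CN+CW_i\log N.\tag{18}
$$

The last ingredient is that the walk initially moves forward in time. Say that the walk from $i$ *strays* if, before cut $(N+1)M$, it makes $N$ intraplane jumps or crosses a rung. Until it crosses a rung, it meets each gate at most once during this interval. We may therefore generate its choices at free gates from an independent configuration $\omega'$ with the unweighted law. Every jump then occurs at a gate that is active in $\omega$ or in $\omega'$. By (8), a given list of distinct gates has this property with probability at most $\prod3q_g$.

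The number of time-ordered lists of gates that could carry $N$ successive intraplane jumps from $i$ is at most

$$
6^N\binom{(N+1)M+N-1}{N}\le(18eM)^N.
$$

Making $N$ jumps thus has probability at most $(54e\delta)^N\le e^{-N}$. With fewer jumps the walk stays within distance $N$ of $i$, so a rung crossing requires an active rung gate in that region. This has probability at most $C\varepsilon N^3\le CN^{-1/2}$. Averaged over the environment, the walk therefore strays with probability at most $CN^{-1/2}$.

A walk that has not strayed by cut $t$ has not returned to $T$, and it sits on a clear site within distance $N$ of $i$. By the Markov property, $(Kf)(i)$ is at most the probability of straying plus the maximum of $f(y,t)$ over these sites. This holds for each of the cuts in (18), and we average over them. When $\mathcal G_i$ fails or the cut is irregular, we use $f\le1$. Equations (9), (17) and (18) then give

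$$
r\le CN^{-1/2}+CN^{-0.475}\log N\le\tfrac12N^{-4/9}=\frac p2\tag{19}
$$

for $N$ larger than an absolute constant. Together with (7), this closes the induction and proves the Proposition.

We can now prove the Theorem. Take $D=D_0$ and a single segment for $T$. Equations (5) and (6) give $\langle S^z_{A,y}\rangle_\beta\ge(1-p)/2$ for every $\beta$ allowed by Table I. We let $\beta\to\infty$ at fixed $\Lambda$. Since $\frac27\cdot\frac49>\frac18$, we have $p/2\le|\lambda|^{-1/8}$. In the rotated frame the problem is symmetric under exchange of the planes. This proves (a).

Put $\mu=\frac12-|\lambda|^{-1/8}$, and take $\lambda_0$ large enough that $\mu\ge\frac14$. Let $\Lambda$ be an $L\times L$ box. Its Hamiltonian with fixed boundary spins differs from the periodic one by an operator of norm $O(L)$. Using its zero-temperature state as a trial state gives

$$
E_L(0)-E_L(h)\ge2\mu hL^2-CL.\tag{20}
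$$

This proves (b).

For (c), the Lieb–Mattis theorem [12] shows that the periodic ground state is a unique singlet. In the rotated frame $O$ is the total $S^z$, and every bond has the form $-\sum_aJ^aS^aS'^a$ with $J^z\ge|J^x|,|J^y|$. For such couplings, Suzuki and Fisher [13] proved that the partition function $Z(h)$ has only imaginary zeros. As $Z$ is even and entire of order at most one, $Z(h)=Z(0)\prod_a(1+h^2/h_a^2)$ with real $h_a$. Following Newman [14], we conclude that

$$
\log\frac{Z(h)}{Z(0)}\le\tfrac12h^2(\log Z)''(0).
$$

Dividing by $\beta$ and letting $\beta\to\infty$ gives

$$
E_L(0)-E_L(h)\le\tfrac12h^2L^2\chi_L.\tag{21}
$$

Combining (20) and (21) at $h=C/(\mu L)$ gives $\chi_L\ge cL$.

The operator $O$ connects the ground state only to triplets at $\mathbf q=0$. It commutes with the intraplane terms, and each rung contributes at most $2J_\perp$ to the double commutator $[O,[H,O]]$. Writing $\Omega_a$ for the excitation energies of these triplets,

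$$
\chi_L=\frac2{L^2}\sum_a\frac{|\langle a|O|0\rangle|^2}{\Omega_a}\le\frac{\langle[O,[H,O]]\rangle}{L^2\Delta_L^2}\le\frac{2J_\perp}{\Delta_L^2}.\tag{22}
$$

This gives the bound on $\Delta_L$ and completes the proof.

Equations (21) and (22) hold for every $\lambda<0$. For small $|\lambda|$, the model is a weak translation-invariant perturbation of independent gapped dimers, and its gap is bounded below uniformly in $L$ [1]. Then $\chi_L$ is bounded and $m_s=0$. Hence $\sup\{\lambda<0:m_s>0\}$ is finite and strictly negative, and it is a quantum phase transition point.

The proof of (a) uses only an upper bound on the rung couplings. It therefore holds unchanged if they vary arbitrarily from site to site in $[0,|J|/\lambda_0]$, with $\lambda$ defined through their common upper bound.

The constant $\lambda_0$ given by our argument is extremely large, and the exponent $1/8$ is unlikely to be optimal, since linear spin-wave theory suggests a moment reduction of order $1/|\lambda|$. We do not determine the position, uniqueness or universality class of the transition, for which the estimates of Ref. [7] remain the guide. We establish order through boundary conditions or an infinitesimal field, and do not bound the two-point order parameter of the periodic singlet. The frustrated case $\lambda>0$ has no positive loop representation of this kind and remains outside the method.

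In summary, the spin-half triangular bilayer with ferromagnetic planes has a magnetically ordered ground state when the interplane coupling is weak, and its moment approaches saturation as $\lambda\to-\infty$. The ordering susceptibility diverges and the triplet gap closes in this regime. The quantum phase transition indicated by the dimer series therefore exists.

---

[1] D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006).

[2] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); E. J. Neves and J. F. Perez, Phys. Lett. A **114**, 331 (1986); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[3] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.

[4] A. Mishra and A. Senthilkumar, arXiv:2612.23527.

[5] E. R. Speer, Lett. Math. Phys. **10**, 41 (1985).

[6] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet* (24 September 2026), Secs. 3 and 4; *The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet* (5 October 2026), Sec. 2. Preprints at github.com/openai/math.

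[7] R. R. P. Singh and N. Elstner, Phys. Rev. Lett. **81**, 4732 (1998); arXiv:cond-mat/9807247.

[8] L. Wang, K. S. D. Beach and A. W. Sandvik, Phys. Rev. B **73**, 014431 (2006).

[9] B. Tóth, Lett. Math. Phys. **28**, 75 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[10] J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009); D. G. Wagner, Bull. Amer. Math. Soc. **48**, 53 (2011).

[11] B. Ráth, Electron. Commun. Probab. **20**, no. 3 (2015).

[12] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[13] M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

[14] C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).
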